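\documentclass[leqno]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{S^{n-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bs}{\bar{\sigma}}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\title{Higher Interior Regularity for Nonlocal Bellman Equations With Rough Homogeneous Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an interior $C^{\max\{1,\sigma\}+\alpha}$ estimate for Bellman equations built from stable operators of order $\sigma$, with an exponent independent of the ellipticity constants and of the regularity of the kernels. In dimension $n$ the gain $\alpha$ is of order $1/n$, up to a logarithm when $\sigma<1$. We then construct singular solutions which show that this order is sharp for small $\sigma$.
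\end{abstract}

\section{Introduction}

We study the interior regularity of viscosity solutions to the nonlocal Bellman equation
\begin{equation}\label{Bellman}
 \sup_{a}\big(L_{\mu_{a}}u(x)-f_{a}(x)\big)=0,\qquad x\in B_{1}\subset\RR^{n}.
\end{equation}
The control $a$ ranges over an arbitrary set, and each $L_{\mu}$ is a stable operator of order $\sigma\in(0,2)$:
\begin{equation}\label{stable}
 L_{\mu}u(x)=\int_{\Sp}\int_{0}^{\infty}\delta_{2}u(x,r\xi)\frac{dr}{r^{1+\sigma}}\,d\mu(\xi),
\end{equation}
with $\delta_{2}u(x,y)=u(x+y)+u(x-y)-2u(x)$. This is the dynamic programming equation for a controlled symmetric stable process. All we ask of the nonnegative measures $\mu_{a}$ is that they belong to the class $\cS=\cS(\lambda,\Lambda)$ defined by
\begin{equation}\label{elliptic}
 \mu(\Sp)\leq\Lambda,\qquad \inf_{|\nu|=1}\int_{\Sp}(\nu\cdot\xi)^{2}\,d\mu(\xi)\geq\lambda>0.
\end{equation}

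The basic example is a measure whose density lies between two positive constants. The corresponding operators are the homogeneous members of the class $\cL_{0}$ of \cite{CS1}, and form the class $\cL_{*}$ of \cite{RS}. Among them are the affine images of the fractional Laplacian used in \cite{CCh,CDV}. Singular measures are allowed as well.

Write $\bs=\max\{1,\sigma\}$. Caffarelli and Silvestre proved $C^{1+\epsilon}$ estimates for fully nonlinear equations with smooth kernels \cite{CS1,CS2}, and $C^{\sigma+\epsilon}$ estimates for Bellman equations \cite{CS3}. Kriventsov \cite{K} removed the smoothness of the kernels from the first result, and asked whether it could be removed from the second. Serra \cite{S} showed that it can, and obtained Schauder estimates; see also \cite{JX}, the book \cite{FR}, and \cite{CRT} for a recent extension. For kernels in $\cL_{0}$ and sufficiently regular data, solutions of Bellman equations therefore belong to $C^{\bs+\epsilon}$. In all of these works $\epsilon$ originates in the Krylov--Safonov theorem, and it depends on the ellipticity constants.

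Ros-Oton, Torres-Latorre, and Weidner \cite{RTW} single out as an open problem whether solutions are any more regular than this, even for smooth kernels. They prove a one-sided bound on $D^{2}u$ and ask if a two-sided one holds, at least for $\sigma\geq1$. Another natural candidate is $C^{1+\sigma/2}$, the optimal regularity in the obstacle problem \cite{CSS,FRS}, which can be viewed as a limiting Bellman equation. (For second-order Bellman equations, solutions with non-Lipschitz Hessian were recently constructed in \cite{F}.)

Our purpose is to show that for stable operators the regularity is governed by the dimension, and not by the ellipticity. Set
\begin{equation}\label{alpha}
 \alpha(n,\sigma)=\frac{c_{0}(2-\sigma)}{n}\quad\text{if }\sigma\geq1,\qquad
 \alpha(n,\sigma)=\frac{c_{0}\,\sigma}{n(1+\sigma\log n)}\quad\text{if }\sigma<1,
\end{equation}
where $c_{0}\in(0,1)$ is a small absolute constant.

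\begin{thm}\label{mainintro}
Let $\bs<\beta\leq\bs+\alpha(n,\sigma)$ and $\gamma=\beta-\sigma$. Let $\mu_{a}\in\cS(\lambda,\Lambda)$, and let $u\in C^{\gamma}(\RR^{n})$ be a bounded viscosity solution of \eqref{Bellman}. Then
\[
 \|u\|_{C^{\beta}(B_{1/2})}\leq C\Big(\|u\|_{C^{\gamma}(\RR^{n})}+\sup_{a}[f_{a}]_{C^{\gamma}(B_{1})}\Big),
\]
where $C$ depends only on $n,\sigma,\beta,\lambda$, and $\Lambda$.
\end{thm}

The ellipticity constants affect $C$, but not the range of $\beta$. The hypotheses on the data are those of \cite{S}. Section 5 contains a version for measures depending on $x$, and one for merely bounded $u$ when the densities are $C^{1}$.

Our second result shows that the factor $1/n$ in \eqref{alpha} is really there.

\begin{thm}\label{exintro}
Let $n\geq4$ and $1/\lfloor n/2\rfloor<\tau<1$. For every sufficiently small $\sigma>0$ there are measures $\mu_{a}$, with densities bounded below and bounded in every $C^{j}(\Sp)$ uniformly in $a$, and a compactly supported $u\in C^{1+\tau\sigma}(\RR^{n})\cap C^{\infty}(\RR^{n}\setminus\{0\})$, such that
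\[
 \sup_{a}L_{\mu_{a}}u=0\quad\text{in }B_{1}.
\]
In $B_{1}\setminus\{0\}$ the function $u$ is positive and homogeneous of degree $1+\tau\sigma$. In particular, $u\notin C^{\beta}(B_{1/2})$ for any $\beta>1+\tau\sigma$.
\end{thm}

Thus solutions need not be $C^{1,1}$, and for $n\geq6$ they need not be $C^{1+\sigma/2}$. Let $\beta^{*}(n,\sigma)$ be the supremum of the $\beta$ for which every bounded solution of every equation $\sup_{a}L_{\mu_{a}}u=0$, with densities as in Theorem \ref{exintro}, lies in $C^{\beta}(B_{1/2})$. Corollary \ref{bounded} and Theorem \ref{exintro} give, for $n\geq4$,
\[
 \frac{c_{0}}{n}\leq\liminf_{\sigma\to0}\frac{\beta^{*}(n,\sigma)-1}{\sigma}\leq\limsup_{\sigma\to0}\frac{\beta^{*}(n,\sigma)-1}{\sigma}\leq\frac{2}{n-1}.
\]

The proof of Theorem \ref{mainintro} uses no Harnack inequality. Following the blow-up method of \cite{S}, we reduce it to a Liouville theorem. We then show that the blow-up limits are convex. For smooth kernels, convexity of this kind was obtained in \cite{RTW} by the Bernstein technique; here it comes from the strong maximum principle. At that point the ellipticity constants can be discarded. A stable operator is a superposition of one-dimensional operators, so the equation implies that through each point there is a line along which the derivative of order $\sigma$ is at least as large as it is at the minimum of $u$. This property survives every linear change of variables. We show that it forces a determinant attached to the sublevel sets to grow at a fixed rate. Dividing this rate among $n$ directions gives \eqref{alpha}.

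Section 2 collects preliminaries. The estimate for convex functions, which is the core of the paper, is in Section 3. The use of affine normalizations there is inspired by Caffarelli's theory of the Monge--Amp\`ere equation \cite{C}, and the determinant argument for $\sigma\geq1$ is borrowed from least squares estimation \cite{LW}. Section 4 proves the Liouville theorem, and Section 5 deduces the interior estimate.

In Section 6 we prove Theorem \ref{exintro}. As $\sigma\to0$, finding a homogeneous solution becomes a problem in convex geometry: one needs a body which is almost filled by the convex hull of the midpoints of its affine diameters. We obtain one by perturbing the vertices of a product of cross-polytopes, in the spirit of the construction of acute sets in \cite{GH}.

We do not determine $\beta^{*}(n,\sigma)$ for any fixed $\sigma$, and our examples require $\sigma$ to be small. Does $\beta^{*}(n,\sigma)$ tend to $\bs$ as $n\to\infty$ for each $\sigma$? Does $C^{1+\sigma/2}$ regularity hold in the plane? The question of $C^{1,1}$ regularity for $\sigma\geq1$ is also not settled here.

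\section{Preliminaries}

In Sections 2--5 we assume $\bs<\beta<\min\{2,1+\sigma\}$, so that $\gamma=\beta-\sigma\in(0,1)$.

\subsection{Viscosity Solutions}

We call $x$ an \emph{upper point} of $u$ if a quadratic polynomial $Q$ touches $u$ from above at $x$, on some ball $B_{\rho}(x)$. \emph{Lower points} are defined by touching from below. We use the following property of viscosity solutions \cite{CS1}. At an upper point $x\in B_{1}$, the function equal to $Q$ in $B_{\rho}(x)\subset B_{1}$ and to $u$ elsewhere satisfies \eqref{Bellman} at $x$ with $\geq$ in place of $=$. At a lower point the opposite inequality holds.

The class $\cS$ is weakly compact. We will need the usual power barrier (compare \cite[Section 9]{CS1}).

\begin{lem}\label{barrier}
There are $p>0$ and a smooth positive function $b$, equal to $|x|^{-p}$ for $|x|\geq1/2$, such that $\inf_{\mu\in\cS}L_{\mu}b(x)>0$ whenever $|x|\geq1$.
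\end{lem}

\begin{proof}
We use only that $b$ is nonnegative and equals $|\cdot|^{-p}$ in $B_{|x|/2}(x)$, so by scaling we may take $|x|=1$. Let $p\geq4$ and $t=p^{-1/2}$. The even derivatives of $s^{-p/2}$ are positive, so for $|y|\leq t$,
\[
 \delta_{2}b(x,y)\geq p(p+2)(1+|y|^{2})^{-p/2-2}(x\cdot y)^{2}-p|y|^{2}\geq\tfrac{1}{3}p^{2}(x\cdot y)^{2}-p|y|^{2}.
\]
For other $y$ we have $\delta_{2}b(x,y)\geq-2$. Hence $t^{\sigma}L_{\mu}b(x)\geq\frac{p\lambda/3-\Lambda}{2-\sigma}-\frac{2\Lambda}{\sigma}$, which is positive for $p$ large.
\end{proof}

\subsection{Approximation by Affine Functions}

Let $E(u;x,r)$ be the distance in $L^{\infty}(B_{r}(x))$ from $u$ to the affine functions. For continuous $u$ we have $|\delta_{2}u(x,y)|\leq4E(u;x,|y|)$. A \emph{gauge} is a positive function $\omega$ on $(0,\infty)$ such that $\omega(r)r^{-\gamma}$ is nondecreasing and $\omega(r)r^{-\beta}$ is nonincreasing. The gauges with $\omega(1)=1$ are compact under locally uniform convergence.

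\begin{lem}\label{chain}
Let $R\geq1$ and let $\omega$ be a gauge with $\omega(1)=1$. Suppose $v$ is continuous, $|v|\leq1$ on $B_{1}$, and $E(v;x,r)\leq4\omega(r)$ for all $B_{r}(x)\subset B_{20R}$. Then
\[
 |v(x+h)-v(x)|\leq C|h|^{\gamma}(1+|x|)^{\beta-1}\qquad\text{for }|x|\leq2R,\ |h|\leq1.
\]
\end{lem}

\begin{proof}
The best affine approximations on $B_{2^{i}}$ and $B_{2^{i+1}}$ differ by at most $C2^{i\beta}$ on $B_{2^{i}}$. As $\beta>1$, summing gives $|v|\leq Cr^{\beta}$ on $B_{r}$ for $1\leq r\leq8R$. Now let $l_{i}$ be the best approximation on $B_{r_{i}}(x)$, where $r_{i}=2^{i}|h|$, and stop at the first $r_{i}\geq1+|x|$. The last slope is at most $C(1+|x|)^{\beta-1}$, and $|\nabla l_{i+1}-\nabla l_{i}|\leq C(r_{i}^{\gamma-1}+r_{i}^{\beta-1})$. So $|\nabla l_{0}|\leq C(|h|^{\gamma-1}+(1+|x|)^{\beta-1})$, while $|v-l_{0}|\leq4|h|^{\gamma}$ on $B_{|h|}(x)$.
\end{proof}

\subsection{Entire Solutions}

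Blow-up limits grow too fast for $L_{\mu}$ to be defined, so as in \cite{S} we work with differences. Put
\[
 J_{u}(z,x;y)=\int_{0}^{\infty}\big(\delta_{2}u(z,ry)-\delta_{2}u(x,ry)\big)\frac{dr}{r^{1+\sigma}}.
\]
Suppose that $E(u;x,r)\leq\omega(r)$ for a gauge $\omega$ and all $x,r$, or that $u$ is convex and $|u(x)|\leq C(1+|x|)^{\beta}$. Then the difference in the integrand is $O(r^{\beta-1})$ at infinity, and $\beta-1<\sigma$. If $x$ is an upper point and $z$ a lower point, this difference is at least $-Cr^{2}$ for small $r$. So $J_{u}(z,x;y)$ is well defined in $(-\infty,+\infty]$.

\begin{defn}\label{entire}
A continuous function $u$ on $\RR^{n}$ is an \emph{entire solution} if $E(u;x,r)\leq\omega(r)$ for some gauge $\omega$ and all $x,r$, and if for every upper point $x$ there is $\mu\in\cS$ such that
\[
 \int_{\Sp}J_{u}(z,x;\xi)\,d\mu(\xi)\leq0\qquad\text{for all lower points }z.
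\]
\end{defn}

This notion is preserved by translations, dilations, positive multiples, and the addition of affine functions. Given functions $v_{j}$, call a bounded sequence $x_{j}$ \emph{upper} if each $v_{j}$ is touched from above at $x_{j}$, on a ball of fixed radius, by quadratic polynomials with uniformly bounded Hessians. Define \emph{lower} sequences similarly. We allow these sequences to be indexed by any subsequence.

\begin{lem}\label{compact}
Let $v_{j}$ satisfy the hypotheses of Lemma \ref{chain} with gauges $\omega_{j}$ and radii $R_{j}\to\infty$. Assume that for every upper sequence $x_{j}$ there are $\mu_{j}\in\cS$ and $\rho_{j}\to0$ such that all lower sequences $z_{j}$ satisfy
\begin{equation}\label{approx}
 \limsup_{j\to\infty}\int_{\Sp}\int_{\rho_{j}}^{R_{j}}\big(\delta_{2}v_{j}(z_{j},r\xi)-\delta_{2}v_{j}(x_{j},r\xi)\big)\frac{dr}{r^{1+\sigma}}\,d\mu_{j}(\xi)\leq0.
\end{equation}
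Then a subsequence of $v_{j}$ converges locally uniformly to an entire solution. The assumption \eqref{approx} holds whenever the $v_{j}$ are themselves entire solutions.
\end{lem}

\begin{proof}
By Lemma \ref{chain}, we may assume that $v_{j}\to v$ and $\omega_{j}\to\omega$. Then $E(v;x,r)\leq4\omega(r)$. Let $Q$ touch $v$ from above at $x$. The maximum points of $v_{j}-Q-|\cdot-x|^{2}$ on a small closed ball about $x$ form an upper sequence $x_{j}\to x$. Pass to a subsequence with $\mu_{j}\rightharpoonup\mu$. Any lower point $z$ of $v$ is likewise the limit of a lower sequence $z_{j}$.

Fix $\rho>0$ small. The range $\rho_{j}<r<\rho$ contributes at least $-C\rho^{2-\sigma}$ to \eqref{approx}. By Lemma \ref{chain}, the inner integral over $\rho<r<R_{j}$ converges uniformly in $\xi$ to the corresponding integral for $v$ over $r>\rho$, which is continuous in $\xi$. The $\mu$-integral of this limit is therefore at most $C\rho^{2-\sigma}$. Let $\rho\to0$ and use Fatou's lemma.

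For entire solutions, the same bounds show that the integral in \eqref{approx} is at most $C(\rho_{j}^{2-\sigma}+R_{j}^{\beta-1-\sigma})$.
\end{proof}

\section{The Affine-Invariant Estimate}

This section is about convex functions, and no ellipticity constants appear in it. The letters $c,C$ denote absolute constants, and $C_{u}$ denotes constants which may depend on all the data.

\begin{thm}\label{convexthm}
Let $u:\RR^{k}\to[0,\infty)$ be convex, with $u(0)=0$ and $u(z)\leq C_{u}(1+|z|)^{\beta}$. Assume that $u$ does not vanish identically on any line through the origin, and that
\begin{equation}\label{star}
 \text{for every upper point }x\text{ there is }y\neq0\text{ with }J_{u}(0,x;y)\leq0.
\end{equation}
Then $\beta>\bs+\alpha(k,\sigma)$.
\end{thm}

The hypotheses are invariant under multiplication of $u$ by a positive constant, and under invertible linear changes of variables. Since $J_{u}(0,x;y)$ is homogeneous in $y$, we may take $|y|=1$ in \eqref{star} in any system of coordinates. We write
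\[
 g(y)=u(y)+u(-y)=\delta_{2}u(0,y).
\]
This function is even, convex, and coercive.

The cases $\sigma\geq1$ and $\sigma<1$ are treated separately. In each, we first use a determinant to select a height and a Euclidean structure, and then contradict \eqref{star}.

\begin{lem}\label{large}
If $\sigma\geq1$, then $\beta-\sigma\geq c(2-\sigma)/k$.
\end{lem}

\begin{proof}
Suppose that $2k(\beta-\sigma)<\epsilon\leq1/20$. It suffices to prove that $\epsilon\geq c(2-\sigma)$.

For $j\geq0$, let $\|\cdot\|_{j}$ be the norm with unit ball $\{g\leq2^{j}\}$, and set $N_{j}=2^{j/\sigma}\|\cdot\|_{j}$. The growth of $u$ gives
\[
 N_{j}(y)\leq C_{u}2^{j(1/\sigma-1/\beta)}|y|\leq C_{u}2^{j(\beta-\sigma)}|y|.
\]
We define positive definite quadratic forms $S_{j}$ recursively, starting from any $S_{0}\leq N_{0}^{2}$. Let $\eta_{j}=\max N_{j}^{2}/S_{j-1}$. Choose a linear functional $l_{j}$ with $|l_{j}|\leq N_{j}$ and with equality at a point where this maximum is attained. Put $S_{j}=S_{j-1}+l_{j}^{2}$. Then
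\[
 N_{j}^{2}\leq\eta_{j}S_{j-1},\qquad S_{j}\leq(1+\eta_{j})S_{j-1},\qquad \det S_{j}=(1+\eta_{j})\det S_{j-1},\qquad S_{j}\leq\sum_{i=0}^{j}N_{i}^{2}.
\]
The last inequality gives $\det S_{j}\leq C_{u}2^{2kj(\beta-\sigma)}$, so $e^{-\epsilon j}\det S_{j}$ attains its maximum at some index $j$. For this index and all $i\geq1$ we have $\prod_{m=1}^{i}(1+\eta_{j+m})\leq e^{\epsilon i}$, and hence
\[
 N_{j+i}^{2}\leq\eta_{j+i}\prod_{m=1}^{i-1}(1+\eta_{j+m})\,S_{j}\leq(e^{\epsilon i}-1)S_{j}.
\]
Divide $u$ by $2^{j}$, which shifts the indices and multiplies all the norms $N_{i}$ by the same constant. After a linear change of variables we obtain
\begin{equation}\label{normalB}
 \sum_{i=-j}^{0}N_{i}(y)^{2}\geq|y|^{2},\qquad N_{i}(y)^{2}\leq(e^{\epsilon i}-1)|y|^{2}\quad\text{for }i\geq1.
\end{equation}

Set $R=\epsilon^{-1/2}$. We have $e^{\epsilon i}-1\leq C\epsilon2^{i/5}$ and $\frac{1}{\sigma}-\frac{1}{10}\geq\frac{1}{\sigma+1/2}$. So $\|y\|_{i}\leq C2^{-i/(\sigma+1/2)}|y|/R$ for $i\geq1$, which implies
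\begin{equation}\label{growthB}
 u(y)\leq g(y)\leq C(1+|y|/R)^{\sigma+1/2}.
\end{equation}
Let $A=1+\max_{\bar{B}_{2R}}u\leq C$, and let $x$ maximize $u(z)-A|z|^{2}/R^{2}$ on $\bar{B}_{2R}$. Comparing with $z=0$ shows that $|x|<R$. Thus $x$ is an upper point, and $\delta_{2}u(x,y)\leq C|y|^{2}/R^{2}$ for $|y|\leq R$. For $|y|\geq R$, convexity gives
\[
 u(y+x)-u(y)\leq\frac{R}{|y|}\,u\Big(y+\frac{|y|}{R}x\Big)\leq C(|y|/R)^{\sigma-1/2}.
\]
As $u(x)\geq0$, it follows that $\delta_{2}u(x,y)-g(y)\leq C(|y|/R)^{\sigma-1/2}$ for these $y$. By \eqref{star} there is therefore a unit vector $\xi$ with
\[
 \int_{0}^{R}g(r\xi)\frac{dr}{r^{1+\sigma}}\leq\frac{C}{2-\sigma}R^{-\sigma}.
\]

On the other hand, $g(r\xi)>2^{i}$ for $r>1/\|\xi\|_{i}$. Using the layer cake formula, $\sigma\leq2$, and \eqref{normalB},
\[
 \int_{0}^{\infty}\min\{g(r\xi),1\}\frac{dr}{r^{1+\sigma}}\geq\frac{1}{2\sigma}\sum_{i=-j}^{0}N_{i}(\xi)^{\sigma}\geq\frac{1}{4}\Big(\sum_{i=-j}^{0}N_{i}(\xi)^{2}\Big)^{\sigma/2}\geq\frac{1}{4}.
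\]
The range $r>R$ contributes at most $R^{-\sigma}$ to this integral. We conclude that $\epsilon^{\sigma/2}=R^{-\sigma}\geq c(2-\sigma)$. Since $(2-\sigma)^{2/\sigma}\geq c(2-\sigma)$ for $1\leq\sigma<2$, the lemma follows.
\end{proof}

When $\sigma<1$ we must show that $u$ stays away from cones, and for this we look at its slopes. Let $u^{*}\geq0$ be the Legendre transform of $u$, and let $P_{t}=\{u^{*}\leq t\}$ for $t>0$. These sets are compact and convex, and they contain $0$. By convexity, $P_{t}\subset P_{t'}\subset(t'/t)P_{t}$ for $t\leq t'$. Each $P_{t}$ spans $\RR^{k}$, since otherwise all subgradients of $u$ would be orthogonal to a fixed line. Let $H_{t}$ be the positive definite matrix of largest determinant such that
\[
 H_{t}p\cdot p\leq1\qquad\text{for all }p\in P_{t}.
\]

\begin{lem}\label{ellipsoids}
Suppose that $2k(\beta-1)<\epsilon\leq1$. After multiplying $u$ by a positive constant and changing variables linearly, the following hold.
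\begin{itemize}
 \item[(i)] There are finitely many unit vectors $p_{i}\in P_{1}$ and weights $c_{i}>0$ with $\sum c_{i}\,p_{i}\otimes p_{i}=I$ and $\sum c_{i}=k$.
 \item[(ii)] For $t\geq1$ and $\delta=\epsilon\log t$, we have $H_{t}\geq e^{-1-\delta}I$ and $\tr H_{t}^{-1}\leq k+7\delta e^{\delta}$.
 \item[(iii)] For $Z\geq2$, every subgradient of $u$ at a point of $\bar{B}_{Z}$ belongs to $P_{Z^{4}}$.
\end{itemize}
\end{lem}

\begin{proof}
If $p\in P_{t}$ and $t\geq1$, testing $p\cdot z\leq t+u(z)$ with $|z|=t^{1/\beta}$ gives $|p|\leq C_{u}t^{\beta-1}$. So the continuous function $t^{\epsilon}\det H_{t}$ tends to infinity, and attains its minimum over $[1,\infty)$. We normalize so that the minimum point becomes $t=1$ and $H_{1}=I$. Then $\det H_{t}\geq t^{-\epsilon}$ for $t\geq1$.

The unit ball is now the ellipsoid of least volume containing $P_{1}\cup(-P_{1})$. Statement (i) is John's characterization of this position \cite{J}; the signs of the contact points are irrelevant.

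By (i), $\tr H_{t}=\sum c_{i}H_{t}p_{i}\cdot p_{i}\leq k$. The eigenvalues $m_{j}$ of $H_{t}$ thus satisfy
\[
 \sum(m_{j}-1-\log m_{j})\leq\delta,\qquad \sum(1-m_{j})\leq-\sum\log m_{j}\leq\delta.
\]
The terms of the first sum are nonnegative, so $m_{j}\geq e^{-1-\delta}$. Moreover,
\[
 \frac{1}{m}-1=(1-m)+\frac{(1-m)^{2}}{m}\leq(1-m)+2\max\{1,1/m\}(m-1-\log m)
\]
for every $m>0$. Summing over the eigenvalues proves (ii).

Finally, let $q\in\partial u(z)$ with $|z|\leq Z$, and suppose that $t=u^{*}(q)>1$. Then $t=q\cdot z-u(z)\leq|q|Z$, and $|q|\leq(et)^{1/2}$ by (ii). So $t\leq eZ^{2}\leq Z^{4}$.
\end{proof}

\begin{lem}\label{small}
If $\sigma<1$, then $\beta-1\geq c\sigma/\big(k(1+\sigma\log k)\big)$.
\end{lem}

\begin{proof}
Set
\[
 \ell=10^{6}k^{2},\qquad R=10^{5}k\ell,\qquad \epsilon=\frac{c_{1}}{\log R+1/\sigma},
\]
with $c_{1}$ a small absolute constant. We assume that $2k(\beta-1)<\epsilon$, normalize as in Lemma \ref{ellipsoids}, and look for a contradiction.

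By (i), $u(z)\geq p_{i}\cdot z-1$, and $\max_{i}|p_{i}\cdot\xi|\geq k^{-1/2}$ for every unit vector $\xi$. As $u\geq0$, this gives
\begin{equation}\label{width}
 g(r\xi)\geq\big(r/\sqrt{k}-1\big)^{+}.
\end{equation}
By (ii) and (iii), $u$ is $3$-Lipschitz on $\bar{B}_{2R}$ if $c_{1}$ is small. Let $x_{i}$ maximize $u(z)-|z-Rp_{i}|^{2}/(2\ell)$ on $\bar{B}_{R}(Rp_{i})$. Then
\begin{equation}\label{touch}
 |x_{i}-Rp_{i}|\leq6\ell,\qquad u(x_{i})\geq u(Rp_{i})\geq R-1,\qquad \delta_{2}u(x_{i},y)\leq|y|^{2}/\ell\quad\text{for }|y|\leq R/2,
\end{equation}
and $x_{i}$ is an upper point. Let $\xi_{i}$ be the unit vector given by \eqref{star} at $x_{i}$, and put
\[
 F_{i}(r)=\delta_{2}u(x_{i},r\xi_{i})\geq0,\qquad D_{i}(r)=F_{i}(r)-g(r\xi_{i}),\qquad D=\sum c_{i}D_{i}.
\]
Then $\int_{0}^{\infty}D(r)r^{-1-\sigma}dr\geq0$. We will show that this integral is negative.

Let $r_{1}=\ell/\sqrt{k}$. For $r\leq r_{1}$, \eqref{width} and \eqref{touch} give $D_{i}(r)\leq\min\{1,r^{2}/\ell\}$. Since $R^{1-\sigma}\ell^{\sigma/2}\geq\ell^{1/2}=1000k$, we get
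\begin{equation}\label{near}
 \int_{0}^{r_{1}}D(r)\frac{dr}{r^{1+\sigma}}\leq\frac{2k}{\sigma}\ell^{-\sigma/2}\leq\frac{R^{1-\sigma}}{500\,\sigma}.
\end{equation}

Now fix $r\geq r_{1}$. Let $t=(2R+r)^{4}$, $H=H_{t}$, and $\delta=\epsilon\log t$. Choose $q_{i}^{\pm}\in\partial u(x_{i}\pm r\xi_{i})$, and write $q_{i}^{\pm}=\bar{q}_{i}\pm d_{i}$. By (iii), $q_{i}^{\pm}\in P_{t}$. Hence $H\bar{q}_{i}\cdot\bar{q}_{i}+Hd_{i}\cdot d_{i}\leq1$, and $|\bar{q}_{i}|\leq2e^{\delta/2}$ by (ii). The subgradient inequalities give
\[
 D_{i}\leq2x_{i}\cdot\bar{q}_{i}-2u(x_{i}),\qquad F_{i}\leq2r|d_{i}|.
\]
We also have
\[
 2p_{i}\cdot\bar{q}_{i}\leq H^{-1}p_{i}\cdot p_{i}+H\bar{q}_{i}\cdot\bar{q}_{i}\leq H^{-1}p_{i}\cdot p_{i}+1-e^{-1-\delta}|d_{i}|^{2}.
\]
Combining these with \eqref{touch}, and setting $\kappa=Re^{-1-\delta}/(4r^{2})$, we find
\[
 D_{i}+\kappa F_{i}^{2}\leq R\,(H^{-1}p_{i}\cdot p_{i}-1)+26\ell e^{\delta}.
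\]
Let $s=r/(2\sqrt{k})$. By \eqref{width}, $g(r\xi_{i})\geq s$, so $F_{i}^{2}\geq2sF_{i}-s^{2}\geq2sD_{i}+s^{2}$. Insert this, multiply by $c_{i}$, and sum. By (i) and (ii),
\begin{equation}\label{key}
 (1+2\kappa s)D(r)\leq R\Big(7\delta e^{\delta}+26\cdot10^{-5}e^{\delta}-\frac{e^{-1-\delta}}{16}\Big).
\end{equation}

Let $r_{2}=Re^{30/\sigma}$. If $c_{1}$ is small, then $\delta\leq10^{-4}$ for $r\leq r_{2}$, and the right side of \eqref{key} is at most $-R/50$. Also $2\kappa s\leq1$ for $r\geq R$. Therefore $D\leq0$ on $[r_{1},R]$ and $D\leq-R/100$ on $[R,r_{2}]$. For $r\geq r_{2}$, again with $c_{1}$ small, \eqref{key} gives
\[
 D(r)\leq7Re^{2\delta}=7R(2R+r)^{8\epsilon}\leq14R(r/R)^{\sigma/2}.
\]
It follows that
\[
 \int_{r_{1}}^{\infty}D(r)\frac{dr}{r^{1+\sigma}}\leq\frac{R^{1-\sigma}}{\sigma}\Big(-\frac{1-e^{-30}}{100}+28e^{-15}\Big)\leq-\frac{R^{1-\sigma}}{200\,\sigma}.
\]
Together with \eqref{near}, this is the desired contradiction.
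\end{proof}

\begin{proof}[Proof of Theorem \ref{convexthm}]
Take $c_{0}$ in \eqref{alpha} smaller than the constants in Lemmas \ref{large} and \ref{small}.
\end{proof}

\section{The Liouville Theorem}

\begin{thm}\label{liouville}
If $\beta\leq\bs+\alpha(n,\sigma)$, then every entire solution is affine.
\end{thm}

To apply Theorem \ref{convexthm} we need convexity. We get it in two steps, the first of which is a strong minimum principle for second differences. Ellipticity is used here only qualitatively.

\begin{lem}\label{smp}
Let $u$ be an entire solution and $h\in\RR^{n}$. If $\delta_{2}u(\cdot,h)$ attains its infimum, then it is constant.
\end{lem}

\begin{proof}
Let $W=\delta_{2}u(\cdot,h)-\min\delta_{2}u(\cdot,h)$, and suppose that $W>0$ on some ball $\bar{B}_{s}(x_{1})$. Let $\Psi$ be a positive multiple of $b((\cdot-x_{1})/s)$, with $b$ from Lemma \ref{barrier}, which is smaller than $W$ on this ball. The function $W-\Psi$ is negative where $W=0$, and $\Psi\to0$ at infinity. So $W-\Psi$ has a negative global minimum at some $x_{0}\notin\bar{B}_{s}(x_{1})$, and
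\begin{equation}\label{strict}
 \inf_{\mu\in\cS}L_{\mu}\Psi(x_{0})>0.
\end{equation}
Subtracting from $\Psi$ a small multiple of $|x-x_{0}|^{2}/(1+|x-x_{0}|^{2})$, we make the minimum strict and keep \eqref{strict}.

Let $(x_{j},z_{j}^{+},z_{j}^{-})$ minimize
\[
 u(z^{+})+u(z^{-})-2u(x)-\Psi(x)+j|z^{+}-x-h|^{2}+j|z^{-}-x+h|^{2}
\]
over $|x-x_{0}|\leq1$ and $|z^{\pm}-x\mp h|\leq1$. Then $x_{j}\to x_{0}$ and $z_{j}^{\pm}\to x_{0}\pm h$. For large $j$, $x_{j}$ is an upper point and $z_{j}^{\pm}$ are lower points. Put
\[
 T_{j}(y)=\delta_{2}u(z_{j}^{+},y)+\delta_{2}u(z_{j}^{-},y)-2\delta_{2}u(x_{j},y).
\]
Translating all three points by $\pm y$ shows that $T_{j}(y)\geq\delta_{2}\Psi(x_{j},y)$ for $|y|\leq1/2$. For $|y|>1/2$ we have $|T_{j}(y)|\leq C|y|^{\beta-1}$, and $T_{j}$ converges locally uniformly to $\delta_{2}W(x_{0},\cdot)\geq\delta_{2}\Psi(x_{0},\cdot)$. With $\mu_{j}$ the measure given by Definition \ref{entire} at $x_{j}$, we obtain
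\[
 0\geq\int_{\Sp}\int_{0}^{\infty}T_{j}(r\xi)\frac{dr}{r^{1+\sigma}}\,d\mu_{j}(\xi)\geq L_{\mu_{j}}\Psi(x_{0})-o(1).
\]
This contradicts \eqref{strict}.
\end{proof}

\begin{lem}\label{convex}
Every entire solution is convex.
\end{lem}

\begin{proof}
Let $\omega$ be a gauge for $u$, and suppose that
\[
 m=\sup_{x,\,h\neq0}\frac{-\delta_{2}u(x,h)}{\omega(|h|)}\leq4
\]
is positive. Take a maximizing sequence $(x_{j},h_{j})$, and let $l_{j}$ be the best affine approximation to $u$ on $B_{|h_{j}|}(x_{j})$. Set
\[
 v_{j}(x)=\frac{(u-l_{j})(x_{j}+|h_{j}|x)}{\omega(|h_{j}|)},\qquad \omega_{j}(r)=\frac{\omega(|h_{j}|r)}{\omega(|h_{j}|)}.
\]
By Lemma \ref{compact}, we may assume that $v_{j}$ converges to an entire solution $v$, that $\omega_{j}\to\bar{\omega}$, and that $h_{j}/|h_{j}|\to\nu$. Then $\delta_{2}v(x,h)\geq-m\bar{\omega}(|h|)$ for all $x$ and $h\neq0$, while $\delta_{2}v(0,\nu)=-m$ and $\bar{\omega}(1)=1$. Lemma \ref{smp} gives $\delta_{2}v(\cdot,\nu)\equiv-m$. Hence
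\[
 -4m=\delta_{2}v(\nu,\nu)+2\delta_{2}v(0,\nu)+\delta_{2}v(-\nu,\nu)=\delta_{2}v(0,2\nu)\geq-m\bar{\omega}(2)\geq-2^{\beta}m,
\]
which is impossible because $\beta<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By Lemma \ref{convex}, we may subtract a supporting plane and assume $u\geq u(0)=0$. In particular $0$ is a lower point, and $u(z)\leq C(1+|z|)^{\beta}$ by Lemma \ref{chain}. The lines through the origin on which $u$ vanishes, together with $0$, make up a subspace $N$, and $u$ is invariant under translations in $N$. Suppose that $N\neq\RR^{n}$.

Let $x$ be an upper point, and let $\mu$ be as in Definition \ref{entire}. We have $J_{u}(0,x;\xi)=0$ for $\xi\in N$, and $\mu$ is not supported in $N$ by \eqref{elliptic}. So $J_{u}(0,x;\xi)\leq0$ for some $\xi\notin N$. The function induced by $u$ on $\RR^{n}/N\cong\RR^{k}$ therefore satisfies the hypotheses of Theorem \ref{convexthm}. As $\alpha(k,\sigma)\geq\alpha(n,\sigma)$, this is a contradiction. Hence $u\equiv0$.
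\end{proof}

\section{Perturbative Argument}

We now prove Theorem \ref{mainintro}, allowing the measures to depend on $x$. The equation is
\begin{equation}\label{Bellmanx}
 \sup_{a}\big(L_{\mu_{a}(x)}u(x)-f_{a}(x)\big)=0,\qquad x\in B_{1}.
\end{equation}

\begin{thm}\label{main}
Let $\bs<\beta\leq\bs+\alpha(n,\sigma)$ and $\gamma=\beta-\sigma$. Assume that for all $a$ and all $x,z\in B_{1}$,
\begin{itemize}
 \item[(A)] $\mu_{a}(x)\in\cS(\lambda,\Lambda)$,
 \item[(B)] $|\mu_{a}(x)-\mu_{a}(z)|(\Sp)\leq A|x-z|^{\gamma}$,
 \item[(C)] $|f_{a}(x)-f_{a}(z)|\leq C_{0}|x-z|^{\gamma}$.
\end{itemize}
Then every bounded viscosity solution $u\in C^{\gamma}(\RR^{n})$ of \eqref{Bellmanx} satisfies
\[
 \|u\|_{C^{\beta}(B_{1/2})}\leq C\big(\|u\|_{C^{\gamma}(\RR^{n})}+C_{0}\big),
\]
with $C$ depending only on $n,\sigma,\beta,\lambda,\Lambda$, and $A$.
\end{thm}

\begin{proof}
Normalize so that $\|u\|_{C^{\gamma}(\RR^{n})}+C_{0}\leq1$. If $B_{d}(x_{0})\subset B_{1}$, then $u(x_{0}+d\,\cdot)$ solves an equation of the same kind, with the same normalization and with $Ad^{\gamma}$ in place of $A$. By a covering argument, it is enough to treat small $A$.

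For $0<\epsilon<1$, consider the gauge $\omega^{\epsilon}(t)=t^{\gamma}\max\{t,\epsilon\}^{\sigma}$. Let $d(x)=1-|x|$ and
\[
 \Theta=\sup\Big\{\frac{E(u;x,t\,d(x))}{\omega^{\epsilon}(t)}\ :\ x\in B_{1},\ 0<t\leq\tfrac{1}{2}\Big\}\leq\epsilon^{-\sigma}.
\]
We claim that for small $A$ this quantity is bounded independently of $\epsilon$, $u$, and the equation. Letting $\epsilon\to0$ then gives $E(u;x,r)\leq Cr^{\beta}$ for $x\in B_{1/2}$ and $r\leq1/4$, and the theorem follows from Campanato's characterization of $C^{\beta}$.

If the claim fails, there are equations with $A_{j}\to0$, solutions $u_{j}$, and numbers $\epsilon_{j}$ for which $\Theta_{j}\to\infty$. We drop the index $j$ where we can. Choose a pair $(x_{0},r)$ at which the quotient is at least $\Theta/2$, and rescale $B_{d(x_{0})}(x_{0})$ to $B_{1}$. With $K=\Theta\,\omega^{\epsilon}(r)$, we then have
\[
 K/2\leq E(u;0,r)\leq K,\qquad E(u;x,t)\leq4\Theta\,\omega^{\epsilon}(t)\quad\text{for }B_{t}(x)\subset B_{1/4}.
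\]
Since $|u|\leq1$, we have $\Theta r^{\beta}\leq K\leq2$, so $r\to0$. Let $l$ be the best affine approximation to $u$ on $B_{r}$, and set
\[
 v_{j}(x)=\frac{(u-l)(rx)}{K},\qquad \omega_{j}(t)=\frac{\omega^{\epsilon}(rt)}{\omega^{\epsilon}(r)},\qquad R_{j}=\frac{1}{100r},\qquad \rho_{j}=r^{\gamma/\sigma}.
\]
These satisfy the hypotheses of Lemma \ref{chain}, and $E(v_{j};0,1)\geq1/2$.

We check \eqref{approx}. Let $x_{j}$ be an upper sequence and $z_{j}$ a lower sequence, and write $x=rx_{j}$, $z=rz_{j}$, $\rho=\rho_{j}$. Constants may depend on these sequences, but not on $j$. Test \eqref{Bellmanx} on $B_{r\rho}(x)$ with the touching polynomial. This gives an index $a$, which does not depend on $z_{j}$, such that
\[
 \int_{\Sp}\int_{r\rho}^{\infty}\delta_{2}u(x,t\xi)\frac{dt}{t^{1+\sigma}}\,d\mu_{a}(x)\geq f_{a}(x)-r^{\gamma}-CKr^{-\sigma}\rho^{2-\sigma}.
\]
Testing on $B_{r\rho}(z)$ gives, for the same index,
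\[
 \int_{\Sp}\int_{r\rho}^{\infty}\delta_{2}u(z,t\xi)\frac{dt}{t^{1+\sigma}}\,d\mu_{a}(z)\leq f_{a}(z)+CKr^{-\sigma}\rho^{2-\sigma}.
\]
We have $|\delta_{2}v_{j}(z_{j},y)|\leq16\max\{1,|y|^{\beta}\}$ for $|y|\leq R_{j}$, and $|\delta_{2}u|\leq4$ everywhere. By (B), replacing $\mu_{a}(z)$ with $\mu_{j}:=\mu_{a}(x)$ in the second inequality therefore costs at most
\[
 CAr^{\gamma}\big(1+Kr^{-\sigma}(\rho^{-\sigma}+r^{-\gamma})\big)\leq Cr^{\gamma}+CAKr^{-\sigma}.
\]
Now subtract the two inequalities. Both $f_{a}(z)-f_{a}(x)$ and the part of the integral with $t>1/100$ are bounded by $C|x-z|^{\gamma}\leq Cr^{\gamma}$. After multiplying by $r^{\sigma}/K$, we find that the integral in \eqref{approx} is at most
\[
 C\big(\rho^{2-\sigma}+r^{\beta}/K+A\big)\leq C\big(\rho_{j}^{2-\sigma}+\Theta_{j}^{-1}+A_{j}\big)\longrightarrow0.
\]

By Lemma \ref{compact}, a subsequence of $v_{j}$ converges to an entire solution $v$ with $E(v;0,1)\geq1/2$. This contradicts Theorem \ref{liouville}.
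\end{proof}

For regular kernels, the global H\"older assumption can be dropped.

\begin{cor}\label{bounded}
Suppose that the measures $\mu_{a}$ have densities which are uniformly bounded below and uniformly bounded in $C^{1}(\Sp)$. Then every bounded viscosity solution of $\sup_{a}L_{\mu_{a}}u=0$ in $B_{1}$ belongs to $C^{\bs+\alpha(n,\sigma)}(B_{1/2})$, with norm at most $C\|u\|_{L^{\infty}(\RR^{n})}$.
\end{cor}

\begin{proof}
By the interior $C^{1+\epsilon}$ estimate for such kernels \cite[Theorem 13.1]{CS1}, $u$ is Lipschitz in $B_{7/8}$. Let $\chi$ be a smooth cutoff supported in $B_{7/8}$ and equal to $1$ in $B_{3/4}$. In $B_{5/8}$, the function $\chi u$ solves \eqref{Bellman} with $f_{a}=-L_{\mu_{a}}((1-\chi)u)$. These functions are uniformly Lipschitz there, because the gradients of the kernels are bounded by $C|y|^{-n-\sigma-1}$. Apply Theorem \ref{main} on small balls.
\end{proof}

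\section{Singular Solutions}

In this section we prove Theorem \ref{exintro}. Fix $n\geq4$, $m=\lfloor n/2\rfloor$, and $1/m<\tau<1$. By a \emph{density} we mean a smooth, even, positive function $a$ on $\Sp$ with integral $1$. We write $L_{a}$ for the corresponding operator, and $K_{a}(y)=a(y/|y|)|y|^{-n-\sigma}$ for its kernel.

The first lemma is geometric. If $h$ is the support function of a smooth convex body, then $\frac{1}{2}(\nabla h(\xi)+\nabla h(-\xi))$ is the midpoint of a chord joining two parallel supporting planes.

\begin{lem}\label{body}
There are a $1$-homogeneous function $h$, smooth and positive away from $0$, and finitely many densities $a_{j}$, with the following properties.
\begin{itemize}
 \item[(i)] $h-2c|\cdot|$ is convex for some $c>0$.
 \item[(ii)] If $p_{a}=(1-\tau)^{-1}\int_{\Sp}a\nabla h$, then $\nabla h(\Sp)$ lies in the interior of the convex hull of the points $p_{a_{j}}$.
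\end{itemize}
\end{lem}

\begin{proof}
Split $\RR^{n}$ into $m$ orthogonal coordinate subspaces $V_{i}$ of dimension at least $2$. Let $\cV$ be the set of $v=(v_{1},\dots,v_{m})$ such that each $\pm v_{i}$ is a coordinate vector of $V_{i}$ for one choice of sign. The origin is interior to the convex hull of $\cV$. Let $v^{i}$ be obtained from $v$ by changing the sign of $v_{i}$. Then
\begin{equation}\label{midpoints}
 \frac{1}{m}\sum_{i=1}^{m}\frac{v+v^{i}}{2}=\Big(1-\frac{1}{m}\Big)v.
\end{equation}

Move each $v\in\cV$ to a nearby point $w(v)$, whose components $w_{i}(v)\in V_{i}$ are still unit vectors. Since $\dim V_{i}\geq2$, we can arrange for each $i$ that $w_{i}(v^{i})=-w_{i}(v)$ and that $w_{i}$ is injective on $\cV$. Let $P$ be the convex hull of $w(\cV)$, with support function $h_{P}$. For $\xi=w_{i}(v)\in V_{i}$, the linear function $p\mapsto\xi\cdot p$ attains its maximum over $P$ only at $w(v)$, and its minimum only at $w(v^{i})$. So $h_{P}$ is differentiable at $\pm\xi$, and
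\[
 \tfrac{1}{2}\big(\nabla h_{P}(\xi)+\nabla h_{P}(-\xi)\big)=\tfrac{1}{2}\big(w(v)+w(v^{i})\big).
\]
Call these finitely many directions $\xi_{j}$. If the perturbation is small, then by \eqref{midpoints} and $\tau>1/m$, the convex hull of the midpoints above contains $(1-\tau)P$ in its interior.

Approximate $h_{P}$ uniformly on $\Sp$ by smooth support functions \cite[Section 3.4]{Sch}, and add a small multiple of $|\cdot|$ to obtain (i). The gradients of these convex approximations converge at $\pm\xi_{j}$. Property (ii) therefore holds for a close enough approximation $h$, with $a_{j}$ concentrated near $\pm\xi_{j}$.
\end{proof}

Choose a nonzero smooth even function $\varphi$ on $\Sp$ which is orthogonal to $1$ and to every $a_{j}$. For small $\eta>0$, each of the two families of densities $a_{j}^{\pm}=a_{j}\pm\eta\varphi$ still satisfies (ii). Also $\pm\int a_{j}^{\pm}\varphi>0$. From now on $a$ lies in the convex hull of the $a_{j}^{\pm}$.

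Put $\beta=1+\tau\sigma$, $\kappa=(1-\tau)\sigma$, and $U=h^{\beta}$. Define
\[
 W_{a}(z)=-\frac{\sigma}{2}|z|^{\kappa}\int_{\RR^{n}}\big(\delta_{2}U(z,y)-\delta_{2}U(0,y)\big)K_{a}(y)\,dy.
\]
This function is $1$-homogeneous in $z$ and linear in $a$. Let $\chi$ be a smooth radial cutoff, equal to $1$ in $B_{4}$ and supported in $B_{8}$. For $\sigma\to0$ we have
\begin{equation}\label{limits}
 \sigma\int(1-\chi)K_{a}\longrightarrow1,\qquad \sigma\int(1-\chi)\nabla U\,K_{a}\longrightarrow p_{a},
\end{equation}
as one sees in polar coordinates, using that $\nabla U$ is homogeneous of degree $\tau\sigma$.

\begin{lem}\label{limit}
As $\sigma\to0$, $W_{a}(z)\to h(z)-p_{a}\cdot z$ in $C^{2}(\{1/2\leq|z|\leq2\})$, uniformly in $a$. In particular $W_{a}-c|\cdot|$ is convex for small $\sigma$.
\end{lem}

\begin{proof}
Split the kernel as $\chi K_{a}+(1-\chi)K_{a}$. The integral against $\chi K_{a}$ is bounded in $C^{2}$, uniformly for $\sigma\leq1/2$. Indeed, for $|y|\leq1/4$ the $C^{2}$ norm of $\delta_{2}U(\cdot,y)$ on the annulus is $O(|y|^{2})$ and $\delta_{2}U(0,y)=O(|y|)$, while away from $y=0$ derivatives can be moved onto the smooth kernel. For $|y|\geq4$,
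\[
 \delta_{2}U(z,y)-\delta_{2}U(0,y)=z\cdot\big(\nabla U(y)+\nabla U(-y)\big)-2U(z)+O(|y|^{\beta-2}),
\]
with the error measured in $C^{2}$ with respect to $z$. Its integral is bounded as well. Multiplying by $\sigma$ and using \eqref{limits} gives the convergence. The last statement follows from Lemma \ref{body}(i), since the Hessian of a $1$-homogeneous function annihilates the radial direction.
\end{proof}

It remains to truncate $U$ and to choose the right density at each point.

\begin{proof}[Proof of Theorem \ref{exintro}]
Let $\psi\geq0$ be a nonzero smooth function supported in $(4,8)$, and set
\[
 u(z)=\chi(z)U(z)+M\psi(|z|)\varphi(z/|z|).
\]
For $z\in B_{1}$ we have
\[
 G_{a}(z):=-\frac{\sigma}{2}L_{a}u(z)=|z|^{-\kappa}W_{a}(z)+\phi_{a}(z),
\]
where
\[
 \phi_{a}(z)=-\frac{\sigma}{2}\int\big(\delta_{2}(u-U)(z,y)+\delta_{2}U(0,y)\big)K_{a}(y)\,dy
\]
is smooth and linear in $a$. The term containing $M$ is even, so it does not affect $\nabla\phi_{a}(0)$. Thus $\nabla\phi_{a}(0)=\sigma\int\nabla((1-\chi)U)K_{a}$, which tends to $p_{a}$ as $\sigma\to0$ by \eqref{limits}.

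For $x=r_{0}\nu_{0}$ with $|\nu_{0}|=1$,
\begin{equation}\label{gradient}
 r_{0}^{\kappa}\nabla G_{a}(x)=\nabla W_{a}(\nu_{0})-\kappa W_{a}(\nu_{0})\nu_{0}+r_{0}^{\kappa}\nabla\phi_{a}(x).
\end{equation}
Fix a small $\delta>0$, and then fix any sufficiently small $\sigma$. Next choose $M$ so large that $\pm L_{a_{j}^{\pm}}u(0)>0$ for all $j$. By Lemma \ref{limit}, there is $r_{*}>0$ such that for $0<r_{0}<r_{*}$:
\begin{itemize}
 \item the right side of \eqref{gradient} is within $\delta$ of $\nabla h(\nu_{0})-p_{a}$;
 \item $|\nabla\phi_{a}(x)-p_{a}|\leq\delta$;
 \item $G_{a_{j}^{+}}(x)<0<G_{a_{j}^{-}}(x)$ for all $j$.
\end{itemize}
If $\delta$ is small, Lemma \ref{body}(ii) shows that some convex combination $a$ of the $a_{j}^{+}$ has $\nabla G_{a}(x)=0$. The same is true for the $a_{j}^{-}$. Mixing these two combinations, we obtain $a=a(x)$ with
\[
 G_{a}(x)=0,\qquad \nabla G_{a}(x)=0.
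\]
For this $a$, let $q=\nabla\phi_{a}(x)$ and $q_{0}=q\cdot\nu_{0}$. Then $q_{0}\geq h(\nu_{0})-2\delta$ is bounded below by a positive constant.

We claim that $G_{a}\geq0$ in $B_{r_{*}}$, provided $r_{*}$ is small. The constants below are independent of $x$ and $r_{*}$. From \eqref{gradient} and Euler's identity,
\[
 W_{a}(\nu_{0})=-\frac{r_{0}^{\kappa}q_{0}}{1-\kappa},\qquad \nabla W_{a}(\nu_{0})=-r_{0}^{\kappa}\Big(q+\frac{\kappa q_{0}}{1-\kappa}\nu_{0}\Big).
\]
Write $z=r_{0}\rho\nu$ with $|\nu|=1$ and $\rho\geq0$, and let $d=|\nu-\nu_{0}|$. The convexity of $W_{a}-c|\cdot|$ gives $W_{a}(\nu)\geq\nabla W_{a}(\nu_{0})\cdot\nu+cd^{2}/2$. Expanding $\phi_{a}$ about $x$, we find
\[
 \frac{G_{a}(z)}{r_{0}}\geq q_{0}\Big(\rho-\frac{\rho^{1-\kappa}-\kappa}{1-\kappa}\Big)+\frac{c}{2}r_{0}^{-\kappa}\rho^{1-\kappa}d^{2}-C|\rho-\rho^{1-\kappa}|\,d-Cr_{0}\big((\rho-1)^{2}+\rho d^{2}\big).
\]
Put $X=(\rho-1)^{2}/(1+\rho)$ and $Y=r_{0}^{-\kappa}\rho^{1-\kappa}d^{2}$. The first two terms on the right add up to at least $c'(X+Y)$ for some $c'>0$. For the others we have
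\[
 |\rho-\rho^{1-\kappa}|\,d\leq C(r_{0}+|z|)^{\kappa/2}\sqrt{XY},\qquad r_{0}(\rho-1)^{2}=(r_{0}+|z|)X,\qquad r_{0}\rho d^{2}=r_{0}|z|^{\kappa}Y.
\]
They are absorbed when $r_{*}$ is small, which proves the claim.

Thus $L_{a(x)}u\leq0$ in $B_{r_{*}}$, with equality at $x$, for each $x\in B_{r_{*}}\setminus\{0\}$. The functions $L_{a}u$ are equicontinuous, so $\sup_{x}L_{a(x)}u=0$ throughout $B_{r_{*}}$, including the origin. As $u\in C^{\beta}$ and $\beta>\sigma$, it is a classical solution, and hence a viscosity solution. The densities $a(x)$ are convex combinations of finitely many smooth positive functions. Finally, $u=h^{\beta}$ in $B_{r_{*}}$, so $\delta_{2}u(0,y)$ is comparable to $|y|^{\beta}$ there. Rescaling $B_{r_{*}}$ to $B_{1}$ completes the proof.
\end{proof}

\end{document}
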